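# Packing a fixed set of rectangles is NEXP-complete

Claude

*Autonomous unpublished manuscript*

## Abstract

Goemans and Rothvoss proved that one-dimensional bin packing with a constant number of item types is solvable in polynomial time, even when the multiplicities are written in binary. We settle the corresponding question in two dimensions. There is a fixed finite set of integer rectangles for which it is NEXP-complete to decide whether prescribed numbers of copies fit into a given rectangle. Consequently, high-multiplicity strip packing, cutting stock and geometric knapsack with a sufficiently large constant number of item types are unconditionally not in NP. The minimum number of bins is NEXP-hard to approximate within an additive error of OPT^(1−ε). We also prove that tiling a rectangle with unlimited copies of a constant number of given rectangles is NEXP-complete.

## 1. Introduction

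An instance of *high-multiplicity rectangle packing* consists of d rectangle types, a multiplicity for each type, and a W×H container. All numbers are integers written in binary. The question is whether all the items can be placed in the container, axis-parallel and with disjoint interiors. This is the decision version of high-multiplicity strip packing and the one-bin case of two-dimensional cutting stock; see the survey [10].

### Previous results

**One dimension.** Goemans and Rothvoss [8] solved bin packing in polynomial time for every fixed d. Koana and Kumabe [11] recently proved that it is fixed-parameter tractable in d. Koutecký and Zink [12] proved NP-hardness for eight item types when the number of different bin types is unbounded.

**Two dimensions, fixed d.** The known algorithms are approximate. For strip packing with item heights at most 1, Price [16] achieves height OPT+d−1 in polynomial time. Bloch-Hansen, Solis-Oba and Yu [2] improve the additive term for d=3. To our knowledge, it was open whether the exact problem is in P for every fixed d, whether it is in NP, and whether it is NP-hard for some fixed d.

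**Unlimited supply.** For a fixed tile set, tileability of a rectangle is decidable in polynomial time (Bodini [3]), and even in linear time (Lam, Miller and Pak; see [19]). Bower and Michael [4] characterized the boxes that can be tiled by translates of two given bricks. The known hardness results for fixed tile sets use other features:

- Pak and Yang [15] prove NP-completeness for a fixed set of rectangles, with the instance encoded in the boundary of a simply connected region.
- Gottesman and Irani [9] prove NEXP-completeness for tiles with matching rules and prescribed corners.
- Chen and Xie [5] prove #EXP-completeness of counting polyomino tilings of a square, where the decision problem is easy.

### New results

**Theorem 1.** There is a fixed finite set ℛ of rectangles with integer sides for which the following statements hold, whether or not rotations by 90° are allowed.

**(a) Packing.** Given W, H and a multiplicity for each member of ℛ, it is NEXP-complete to decide whether the items fit into a W×H rectangle. This holds even when their total area is exactly WH.

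**(b) Unbounded knapsack.** Given W, H, a profit for each member of ℛ and a target, it is NEXP-complete to decide whether some packing reaches the target, when the supply is unlimited.

**(c) Cutting stock.** Fix ε>0. Given W, H, multiplicities and an integer N, it is NEXP-hard to distinguish instances that fit into N bins of size W×H from instances that need more than N+N^(1−ε) bins.

**Theorem 2.** There is a constant d such that the following problem is NEXP-complete: given d integer rectangles and W, H, decide whether the W×H rectangle can be tiled by translates of them, with unlimited supply.

All reductions are polynomial-time many-one reductions. The nondeterministic time hierarchy theorem [18] gives NP≠NEXP. Thus these problems have neither polynomial-time algorithms nor polynomial-size, efficiently checkable certificates. In particular, the Goemans–Rothvoss theorem fails in the plane even when the item sizes are constants.

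There is also a consequence for inputs that list the items one by one.

**Corollary 3.** If EXP≠NEXP, then the problem in Theorem 1(a), with all numbers written in unary, is in NP but is neither in P nor NP-hard.

The number of types in our construction is a large constant that we do not optimize. We do not settle small d. In particular, pallet loading (one type, with rotations) remains open.

### Method

Our starting point is the work of Aichholzer et al. [1] on two-coloured square tiles. They fix the tile set and let all the complexity come from the interaction between the multiplicities and the dimensions of the rectangle. We use two mechanisms that resemble parts of their analysis.

1. *Scarce tiles are counted line by line.* In our construction, a congruence forces scarce pieces onto every line, and we supply exactly enough of them. This forces a grid structure (Lemma 8).
2. *Surplus tiles go into separate islands in a blank background.* This lets us prescribe the multiplicities without knowing the computation that the packing encodes (Lemma 5).

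We also use three older ideas: storing information in small perturbations of side lengths [15], storing the input in the size of the board [9], and Dehn's bilinear area invariant [6].

Every packing we construct is a grid of nearly square *blocks*, with small *keys* filling the holes at grid vertices. Each row of the grid represents one Wang tile. The keys enforce horizontal matching, and the column heights enforce vertical matching.

## 2. Wang tiles with a predictable inventory

For w∈{0,1}\*, let K(w) be the integer with ternary expansion 1w0. Let D be the set of these integers. They are all divisible by 3. Adding two of them produces no carries, so, as in the classical progression-free construction [7],

$$K_0,K_1,K\in D,\quad K_0+K_1=2K\quad\Longrightarrow\quad K_0=K_1=K. \tag{1}$$

By padding, there is a NEXP-complete language ℒ⊆{0,1}\* that is decidable in nondeterministic time O(2^|w|). Put S={K(w): w∈ℒ}. Deciding whether a given K∈D, written in binary, lies in S is NEXP-hard.

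Fix a one-tape nondeterministic Turing machine with the following behaviour. It starts at the left end of the tape ⊢□…□⊣, which has K−1 cells, where K≥3. It moves at every step and never leaves these cells. It has an accepting run if and only if K∈S, and in that case it has one of length polynomial in K. Such a machine counts the cells, decodes w, and simulates the machine for ℒ in space O(2^|w|)=O(K), using tape compression.

We normalize the machine as follows. Until acceptance, the symbols in the two end cells are marked as left-end and right-end symbols. After acceptance, the machine erases the tape from left to right by writing a new symbol 0. It never writes 0 earlier.

We use the standard simulation by Wang tiles (see [17]). A *Wang tiling* assigns a tile to every cell of ℤ² so that adjacent edges have equal colours. Our tiles are listed below. Every unspecified colour is 0.

- For each tape symbol a, there is a tile with south and north colour a. The tile for a=0 is called *blank*.
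- For each transition (ω,a)↦(ω′,a′), there is a tile with south colour (ω,a) and north colour a′. It has east colour (ω′,→) for a right move, or west colour (ω′,←) for a left move.
- For each state ω and symbol a≠0, there are tiles with south colour a and north colour (ω,a). One has west colour (ω,→), and is omitted if a is a left-end symbol. The other has east colour (ω,←), and is omitted if a is a right-end symbol.
- For the erasing state ω and each right-end symbol a, there is a tile with south colour (ω,a).
- There are three *start tiles*. The tile $t_\vdash$ has north colour (ω₀,⊢), where ω₀ is the initial state, and east colour ∗. The tile $t_\square$ has north colour □, and east and west colour ∗. The tile $t_\dashv$ has north colour ⊣ and west colour ∗.

The *K-start row* is the horizontal word $t_\vdash t_\square^{K-3}t_\dashv$. A Wang tiling is *finite* if it has finitely many nonblank tiles.

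**Lemma 4.** There is a positive integer γ such that:

(i) If K∈S, there is a finite Wang tiling whose nonblank tiles lie in a (K−1)×K^γ box with the K-start row as its bottom row.

(ii) If a Wang tiling contains the K-start row and has finitely many nonblank tiles in each column, then K∈S.

*Proof.* For (i), take the space-time diagram of a short accepting run, including the erasing sweep.

For (ii), consider the K−1 columns of the start row. Suppose the north colours of some row spell a configuration reached before acceptance. None of these colours is 0, so the next row has no start tile in these columns. The end cells cannot receive a head from outside. Hence the next row spells a successor configuration. If the resulting run never accepted, these columns would contain infinitely many nonblank tiles. ∎

The *census* of a finite Wang tiling P is the following integer vector of fixed dimension. For each residue pair (x mod 3, y mod 2) and each pair of tiles (t,t′), not both blank, it counts the cells (x,y) with those residues such that P(x,y)=t and P(x+1,y)=t′.

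**Lemma 5.** Let K∈D be sufficiently large, and put $n=K^{\gamma+3}$. In time polynomial in log K, one can compute a vector z with the following property. If K∈S, there is a finite Wang tiling P with census z such that:

(i) the cells (2,0),…,(K,0) and the cells (K+2,−1),…,(2K,−1) each carry the K-start row;

(ii) every other nonblank cell (x,y) satisfies 2≤x≤2K and K+1<x+Ky<n−K.

*Proof.* The censuses of all finite Wang tilings generate a subgroup Λ of a free abelian group of finite rank. Thus finitely many of them, say z₁,…,z_ν, already generate Λ. Fix finite Wang tilings P₁,…,P_ν with these censuses. They are constants of the reduction.

There is an integer C such that every v∈Λ can be written as $\sum c_i z_i$ with integers $|c_i|\le C\|v\|_1$. Indeed, expand v in a fixed basis of Λ, and expand each basis vector in the $z_i$. Put

$$T=4CK^{\gamma+1},\qquad z=T(z_1+\dots+z_\nu).$$

Suppose K∈S. Place two copies of the pattern from Lemma 4(i), with their bottom rows as prescribed in (i). The resulting census has norm at most $4K^{\gamma+1}$, so it equals $\sum c_i z_i$ with $|c_i|\le T$.

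Above these two patterns, stack $T-c_i$ copies of the nonblank part of each $P_i$. Translate the copies by vectors in 3ℤ×2ℤ so that they use pairwise disjoint rows and lie in columns 2,…,2K. This is possible for large K. The censuses add up to z. The total height is $O(K^{\gamma+1})$, so (ii) holds for large K. ∎

## 3. The rectangles

### Labels

A *label* s consists of a *side* σ∈{0,1}, a *class* c∈ℤ/3, a *phase* in {1,…,5}, and a Wang tile t, subject to these rules:

- In phases 1, 4 and 5, the tile is blank. In phase 2, it is a start tile. In phase 3, it is arbitrary.
- The class is 1 in phase 1, and 0 in phase 5.

Let ζ₀ and ζ₁ be the unique phase-5 labels of sides 0 and 1.

For labels u and v, write u→v if all of the following hold:

- They have the same side, and the class of v is the class of u plus 1.
- Their pair of phases is one of 12, 22, 23, 33, 34, 44, 45.
- The east colour of u's tile equals the west colour of v's tile. This colour is ∗ for the phase pair 22, and 0 for the phase pair 23.

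Because of the classes, u→v implies u≠v and excludes v→u.

A *message* is a triple consisting of a side, a class and a colour. For a label s with side σ, class c and tile t, put

$$\operatorname{out}(s)=(\sigma,c,\operatorname{north}(t)),\qquad \operatorname{in}(s)=(1-\sigma,c,\operatorname{south}(t)).$$

### Blocks and keys

We use *horizontal symbols* E, α, β, and $\ell_s,r_s$ for each label s. We use *vertical symbols* F, and $\varphi_\mu$ for each message μ. Their integer values, and an integer M, are fixed below.

A *block* with parameters (e,f) is a rectangle of width M+e and height M−f. The blocks are:

| Block | e | f |
|---|---|---|
| plain square | 0 | 0 |
| A | α | F |
| B | β | F |
| $L_s$ | $\ell_s$ | 0 in phases 1, 2; $F-\varphi_{\operatorname{in}(s)}$ in phases 3, 4, 5 |
| $R_s$ | $r_s$ | $\varphi_{\operatorname{out}(s)}$ in phases 1, 2, 3; 0 in phase 4; F in phase 5 |
| $G_s$ | $E-\alpha-\beta-\ell_s-r_s$ | F in phase 1; 0 otherwise |

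A block is *wired* if its parameter f involves some $\varphi_\mu$. In that case, μ is its message.

The *keys* are:

| Key | Width | Height |
|---|---|---|
| L-key of s, for each wired $L_s$ | $\ell_s$ | $f(L_s)$ |
| R-key of s, for each wired $R_s$ | $r_s$ | $f(R_s)$ |
| A-key of u→v | $\alpha+\ell_v-\ell_u$ | F |
| B-key of u→v | $\beta+r_v-r_u$ | F |
| central key | $E-\ell_{\zeta_0}-\ell_{\zeta_1}$ | F |

Keys of height F are called *tall*. The set ℛ consists of all blocks and keys.

### Numerical values

Number all the symbols 1,…,τ, and put $U=1000^{\tau+1}$. Give symbol number i the value $U+1000^i$, except that U is replaced by 5U for E and by 2U for F. Then put Q=E+1 and multiply the values of all vertical symbols by Q. Finally, put M=10F.

These values have three properties.

**(V1)** Every nonzero e and every key width lies in (E/6,E). Every nonzero f and every key height lies in (F/3,F]. Also, M≥10·max(E,F).

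**(V2)** Consider an integer linear relation among the horizontal symbols, or among the vertical symbols, whose coefficients have absolute value at most 100. If it holds numerically, then it holds *formally*, that is, coefficient by coefficient.

**(V3)** M and all item heights are divisible by Q, and Q>E.

Properties (V1) and (V3) are immediate. For (V2), divide by Q in the vertical case and reduce modulo U. This gives $\sum c_i1000^i\equiv0\pmod U$. The sum has absolute value less than U, so it is zero, and hence every $c_i$ is zero.

By (V1), a sum of nonzero e's or key widths that is at most E has at most five terms. A sum of nonzero f's or key heights that is at most F has at most two terms. These bounds justify every use of (V2) below.

## 4. Grid tilings

Let p,q≥2 be integers. The container is [0,W]×[0,H], where

$$W=pM+E,\qquad H=qM-F.$$

A horizontal or vertical line is *generic* if it crosses the interior of the container and contains no side of an item.

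An *array* assigns a block to each cell (i,j), for 1≤i≤p and 1≤j≤q, so that the e's in each row sum to E and the f's in each column sum to F.

**Lemma 6.** In an array:

(i) The non-plain blocks of each row are exactly one each of $A,B,G_s,L_s,R_s$, for a single label s. We call s the label of the row.

(ii) The blocks with f≠0 in each column are either one block with f=F, or one wired L-block and one wired R-block with the same message.

*Proof.* The row and column sums hold formally by (V2). In a row, the coefficient of E forces exactly one block $G_s$. The other e's then sum to $\alpha+\beta+\ell_s+r_s$, which gives (i). For (ii), the only ways to write F as a sum of at most two nonzero f's are F itself and $\varphi_\mu+(F-\varphi_\mu)$. ∎

Define the partial sums

$$X(i,j)=\sum_{i'\le i}e(i',j),\qquad Y(i,j)=\sum_{j'\le j}f(i,j').$$

The *standard position* of block (i,j) is

$$[(i-1)M+X(i-1,j),\ iM+X(i,j)]\ \times\ [(j-1)M-Y(i,j-1),\ jM-Y(i,j)].$$

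A *grid tiling* is a tiling of the container by unrotated members of ℛ whose blocks form an array in standard position. Reflections of grid tilings are again grid tilings.

For 1≤i<p and 1≤j<q, the *vertex* (i,j) is the meeting point of columns i, i+1 and rows j, j+1. Put

$$a(i,j)=X(i,j)-X(i,j+1),\qquad b(i,j)=Y(i,j)-Y(i+1,j).$$

Note that |a|≤E and |b|≤F.

**Lemma 7.** The blocks of an array in standard position have disjoint interiors if and only if ab≥0 at every vertex. In that case, the uncovered region consists of one |a|×|b| rectangular *hole* at each vertex with ab>0.

*Proof.* Cut the container into windows along the lines x=(i−½)M and y=(j−½)M. The windows on the boundary are covered exactly. Every other window surrounds one vertex (i,j) and meets only the four blocks around it.

Put x₁=iM+X(i,j), x₂=x₁−a, y₁=jM−Y(i,j) and y₂=y₁+b. Inside the window, the four blocks are the quadrants

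$$\{x\le x_1,\ y\le y_1\},\quad \{x\ge x_1,\ y\le y_2\},\quad \{x\le x_2,\ y\ge y_1\},\quad \{x\ge x_2,\ y\ge y_2\}.$$

The rectangle with opposite corners (x₁,y₁) and (x₂,y₂) is uncovered if ab>0 and is covered twice if ab<0. The rest of the window is covered once. ∎

We next show that a suitable inventory forces a grid tiling. For an item, let ρ be its unrotated width modulo Q. Thus ρ=e for a block, and ρ is the width for a key. For a multiset I of items, define the following quantities, using unrotated dimensions:

$$\Delta_1=WH-\sum_{I}\text{area},\qquad \Delta_2=\sum_I\rho\cdot\text{height}-EH,$$

$$\Delta_3=\sum_{\text{blocks of }I}f-pF,\qquad \Delta_4=qE-\sum_{\text{blocks of }I}e.$$

**Lemma 8.** Suppose I is packed into the container, with rotations by 90° allowed. Then the first nonzero entry of Δ(I)=(Δ₁,Δ₂,Δ₃,Δ₄), if there is one, is positive. Moreover, Δ(I)=0 if and only if the packing is a grid tiling.

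*Proof.* We regard plain squares as unrotated. Clearly Δ₁≥0.

Suppose Δ₁=0, so that the packing is a tiling. The horizontal extents of the items on a generic horizontal line sum to W≡E (mod Q). By (V3), rotated items contribute 0 modulo Q. Hence the values ρ of the unrotated items on the line sum to at least E. Integrating over the lines gives Δ₂≥0.

Suppose also Δ₂=0. Every non-plain item has ρ>0, so no item is rotated. Furthermore, Σρ=E on every generic horizontal line. Therefore:

(★) Every generic horizontal line meets exactly p blocks.

On such a line, the e's of the blocks and the widths of the keys sum to E. So the x-range of the i-th block is contained in [(i−1)M, iM+E] and contains [(i−1)M+E, iM]. Thus every block meets exactly one of the lines x=(i−½)M, and no key meets any of them. Call the blocks on the i-th line *column i*. Their heights sum to H≡−F (mod M), so their f's sum to at least F. Hence Δ₃≥0.

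Suppose also Δ₃=0. Then every column has Σf=F and exactly q blocks, whose y-ranges are the standard ones. The line y=(j−½)M meets the j-th block of every column, so the e's of these p blocks sum to at most E. Hence Δ₄≥0. If Δ₄=0, the blocks fill each of these lines. They therefore form an array in standard position.

Conversely, a grid tiling has Δ₁=Δ₃=Δ₄=0. It also satisfies (★), which gives Δ₂=0. ∎

## 5. Every grid tiling encodes an accepting computation

**Proposition 9.** Let K∈D and suppose p=3q+4−2K. If the container has a grid tiling, with any multiplicities, then K∈S.

*Proof.* Fix a grid tiling, and let $s_j$ be the label of row j. We treat X, Y, a and b as formal expressions in the symbols. By (V2), a and b vanish numerically exactly when they vanish formally. We write [ξ] for the linear functional that extracts the coefficient of a symbol ξ. *Seam j* is the set of vertices between rows j and j+1.

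**Step 1. Every key has the full height of its hole.**

Suppose a generic vertical line meets more than one key in some hole. Then it meets exactly two, and neither is tall. So |b| formally equals one of

$$\varphi_\mu+\varphi_{\mu'},\qquad 2F-\varphi_\mu-\varphi_{\mu'},\qquad F+\varphi_\mu-\varphi_{\mu'}.$$

By Lemma 6(ii), |b| is also a difference of two expressions, each of the form 0, φ, F−φ or F. Comparing coefficients leaves only the third case, with μ=μ′.

The hole therefore has height F, and each generic vertical line through it meets either one tall key, or one L-key and one R-key. So the L-keys and the R-keys in the hole have the same total width, which is positive and at most E. This contradicts (V2), since one total consists of ℓ-symbols and the other of r-symbols.

Thus the keys in a hole stand side by side. Their heights equal |b| and their widths sum to |a|, and both statements hold formally.

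**Step 2. An identity for each seam.**

Let λ be a linear functional on the span of the horizontal symbols. At a hole, a and b have the same sign. By Step 1, the sum of λ(width)·height over the keys at a vertex is therefore λ(a)b. This also holds at a vertex without a hole, where both sides are zero.

The formula defining a gives a(0,j)=a(p,j)=0. Summation by parts now yields

$$\sum_{\text{keys on seam }j}\lambda(\text{width})\cdot\text{height}=\sum_{i=1}^p\bigl(\lambda(e(i,j))-\lambda(e(i,j+1))\bigr)\,Y(i,j). \tag{2}$$

**Step 3. The tall keys on a seam.**

Take λ=[α]+[E]. Then λ(e) is 1 for the block A and 0 for every other block. Since f(A)=F, the value Y(i,j) is F in the column of row j's A-block, and 0 in the column of row j+1's A-block. So the right side of (2) is F.

On key widths, λ is 1 for A-keys and central keys, and 0 otherwise. Hence each seam has exactly one key that is an A-key or a central key. The same argument applies with β and B. Every seam is therefore of one of two kinds:

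- a *central* seam, whose only tall key is one central key;
- an *ordinary* seam, whose tall keys are one A-key and one B-key.

The only ℓ-symbol that can occur in X(i,j) is $\ell_{s_j}$. It occurs precisely when exactly one of the blocks L and G of row j lies in columns 1,…,i. Also, [E]X(i,j) is 1 if G lies in these columns, and 0 otherwise.

At the hole of a central key we have $|a|=E-\ell_{\zeta_0}-\ell_{\zeta_1}$. So the two rows at a central seam have labels ζ₀ and ζ₁.

Now consider an ordinary seam whose A-key has type u→v. The hole of this key contains no other key, except possibly the B-key. The ℓ-part of |a| is thus $\ell_v-\ell_u$, and [E]a=0. This has two consequences.

- The two rows have labels u and v. We direct the seam from the u-row to the v-row.
- The vertex of this hole has both L-blocks of the two rows on one side, and both G-blocks on the other.

In the same way, the vertex of the B-key separates both R-blocks from both G-blocks. For either kind of seam, the two adjacent rows have different labels.

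**Step 4. The rows form two chains.**

We regard a central seam as directed away from both of its rows. Fix a row j with label s. Let d⁺ and d⁻ be the numbers of adjacent seams directed away from it and towards it.

Add the identities (2) for seams j−1 and j, with $\lambda=[\ell_s]$. This functional vanishes on the e's of the neighbouring rows. So the right sides add up to

$$\sum_i\lambda(e(i,j))\bigl(Y(i,j)-Y(i,j-1)\bigr)=f(L_s)-f(G_s).$$

This is also valid for j=1 and j=q. There the term of the missing seam vanishes, because Y(i,0)=0, Y(i,q)=F and λ(E)=0.

Let κ be the number of L-keys of s on the adjacent seams. Evaluating the left sides gives

$$(d^--d^+)F+\kappa f(L_s)=f(L_s)-f(G_s).$$

If $L_s$ is wired, the coefficient of its φ-symbol forces κ=1. Otherwise $f(L_s)=0$. In both cases,

$$d^+-d^-=\begin{cases}1&\text{if }s\text{ has phase }1,\\0&\text{otherwise.}\end{cases}$$

Rows 1 and q touch one seam each. They therefore have phase 1, and their seams are directed away from them. Every other row touches two seams, so it has d⁺=d⁻=1. It follows that there is exactly one central seam, and that all other seams are directed towards it.

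The rows thus form two *chains*, read from the bottom and from the top towards the central seam. One chain ends in ζ₀ and the other in ζ₁. Write the chain of side σ as

$$s(\sigma,1)\to s(\sigma,2)\to\dots\to s(\sigma,n_\sigma),\qquad n_0+n_1=q.$$

Each chain passes through all five phases in order, and s(σ,k) has class k mod 3. Let $K_\sigma$ be its number of rows in phases 1–2, and $m_\sigma$ its number of rows in phases 1–3. By the definition of →, its phase-2 tiles form the $K_\sigma$-start row. Its wired R-blocks are in positions $1,\dots,m_\sigma$, and its wired L-blocks are in positions $K_\sigma+1,\dots,n_\sigma$.

By Lemma 6(ii) and the side component of the messages, sharing a column defines a bijection between the wired R-blocks of chain σ and the wired L-blocks of chain 1−σ. In particular, $m_\sigma=n_{1-\sigma}-K_{1-\sigma}$.

There are 2q+4 blocks with f=F: all the A- and B-blocks, two G-blocks and two R-blocks. Counting columns gives

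$$p=(2q+4)+m_0+m_1=3q+4-K_0-K_1.$$

Hence

$$K_0+K_1=2K. \tag{3}$$

**Step 5. The bijections preserve order.**

We claim that the column indices of the wired L-blocks are strictly monotone along each chain. By Step 3, either every L-block of the chain is to the left of the G-block in its row, or every one is to the right. After reflecting the tiling, we may assume that the chain is the lower one and that its L-blocks are to the left.

Let rows j and j+1 of this chain have labels s and s′, and wired L-blocks in columns c and c′. Lemma 6(ii) gives c≠c′. Suppose c′<c.

By Step 3, the G-block of row j+1 is to the right of column c. So for c′≤i<c, the symbol $\ell_{s'}$ occurs in a(i,j). If b(i,j)≠0, then there is a hole at (i,j), and it contains a key whose width involves $\ell_{s'}$. Such a key is either tall or the L-key of s′. Thus, for all these i, b(i,j) lies in the formal span V of F and $f(L_{s'})$. Summing over i gives

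$$Y(c',j)-Y(c,j)\in V.$$

The partners of both L-blocks lie in the upper chain. Hence Y(c′,j)=0 and $Y(c,j)=f(L_s)$. But $f(L_s)\notin V$, because the messages in(s) and in(s′) have different classes. This contradiction proves c<c′, and hence the claim.

The same proof applies to the wired R-blocks, with r-symbols and B-keys in place of ℓ-symbols and A-keys.

Each of the two bijections therefore either preserves or reverses the order of the positions. It also preserves classes, and $m_\sigma\ge2$. A reversal would send two positions k, k+1 to positions k′, k′−1, which is impossible modulo 3. We conclude that

$$\operatorname{out}(s(\sigma,k))=\operatorname{in}(s(1-\sigma,\,k+K_{1-\sigma}))\qquad(1\le k\le m_\sigma). \tag{4}$$

**Step 6. The chains give a Wang tiling.**

Let t(σ,k) be the tile of s(σ,k) for $1\le k\le n_\sigma$, and the blank tile for all other integers k. Define integers $o_y$, for y∈ℤ, by $o_0=0$ and $o_{y+1}-o_y=K_{(y+1)\bmod2}$. Put

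$$P(x,y)=t(y\bmod2,\ x+o_y).$$

Horizontal neighbours match, by the definition of → and because each chain begins and ends with a blank tile.

The tile above t(σ,k) is $t(1-\sigma,k+K_{1-\sigma})$. There are three cases.

- If $1\le k\le m_\sigma$, the two tiles match by (4).
- If k≤0, the lower tile is blank. The upper tile is blank or a start tile, so its south colour is 0.
- If $k>m_\sigma$, both tiles are blank.

So P is a Wang tiling. Each column has finitely many nonblank tiles, since $o_y$ is strictly increasing. The tiling contains both the K₀-start row and the K₁-start row. Lemma 4(ii) gives K₀,K₁∈S⊆D. By (3) and (1), K=K₀∈S. ∎

## 6. Constructing a grid tiling

For sufficiently large K∈D, put

$$n=K^{\gamma+3},\qquad m=n-K,\qquad q=2n,\qquad p=3q+4-2K. \tag{5}$$

**Proposition 10.** In time polynomial in log K, one can compute an integer vector $I_K$, indexed by ℛ, such that if K∈S, then the container has a grid tiling with multiplicities $I_K$.

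*Proof.* Suppose K∈S, and take z and P from Lemma 5.

**Labels.** For σ∈{0,1} and 1≤k≤n, there is a unique cell (x,y) with

$$1\le x\le2K,\qquad y\equiv\sigma\pmod 2,\qquad x+Ky=k.$$

Let s(σ,k) have side σ, class k mod 3, and tile P(x,y). Give it phase 1, 2, 3, 4 or 5 according as

$$k=1,\qquad 2\le k\le K,\qquad K<k\le m,\qquad m<k<n,\qquad k=n.$$

These are valid labels, by Lemma 5 and because 3 divides n.

For k<n, the tile of s(σ,k+1) is P(x+1,y). This includes the case x=2K, in which both are blank. Hence s(σ,k)→s(σ,k+1).

For k≤m, the tile of s(1−σ,k+K) is P(x,y+1). Since 3 divides K,

$$\operatorname{out}(s(\sigma,k))=\operatorname{in}(s(1-\sigma,k+K)). \tag{6}$$

**The array.** Put g=p/2+n+1, so that g−n=p/2+1 and g+n+1=p−m. For 1≤k≤n, give row k the label s(0,k), and place its five non-plain blocks as follows.

| Block | L | A | G | B | R |
|---|---|---|---|---|---|
| Column | max(1, k−K) | g−k | g | g+k | max(p+1−k, p−m) |

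Place the blocks for the labels s(1,k) by the same rule, followed by the half-turn (i,j)↦(p+1−i, q+1−j). All other cells receive plain squares.

The following schematic shows the placement rule for n=5 and K=2. Dots are plain squares, and lower-case letters are non-plain blocks with f=0.

```
R.......BGA..................l
.R.....B.g.A.................l
..R...B..g..A................L
...r.B...g...A..............L.
...RB....g....A............L..
..L............A....g....BR...
.L..............A...g...B.r...
L................A..g..B...R..
l.................A.g.B.....R.
l..................AGB.......R
```

Each row has Σe=E. Among the blocks with f≠0, each of the first m and last m columns contains exactly one wired L-block and one wired R-block. These have the same message by (6). Every other column contains exactly one block with f≠0, and that block has f=F. So this is an array.

**The holes.** Consider seam k, where 1≤k<n. Put u=s(0,k) and v=s(0,k+1). The value Y(i,k) is:

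- the parameter f of the column's wired L-block, for i≤k−K;
- F, for g−k≤i≤g+k;
- the parameter f of the column's wired R-block, in the last min(k,m) columns;
- 0 in all other columns.

We have a(i,k)=0 if i is less than the column of row k's L-block, or at least the column of its R-block. Among the remaining vertices, b is nonzero only at the following ones.

| i | a(i,k) | b(i,k) | Key that fills the hole |
|---|---|---|---|
| k−K, if k>K | $\ell_u$ | $f(L_u)$ | L-key of u |
| g−k−1 | $-(\alpha+\ell_v-\ell_u)$ | −F | A-key of u→v |
| g+k | $\beta+r_v-r_u$ | F | B-key of u→v |
| p−k, if k≤m | $-r_u$ | $-f(R_u)$ | R-key of u |

On seam n, we have a(i,n)=0 unless m≤i≤p−m. Also, Y(i,n)=0 for m<i≤p/2, and Y(i,n)=F for p/2<i≤p−m. This leaves three vertices.

| i | a(i,n) | b(i,n) | Key that fills the hole |
|---|---|---|---|
| m | $\ell_{\zeta_0}$ | $f(L_{\zeta_0})$ | L-key of ζ₀ |
| p/2 | $-(E-\ell_{\zeta_0}-\ell_{\zeta_1})$ | −F | central key |
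| p−m | $\ell_{\zeta_1}$ | $f(L_{\zeta_1})$ | L-key of ζ₁ |

The seams above n follow by the half-turn, with the two sides exchanged. In every case ab≥0, and every hole is filled by one key. By Lemma 7, we have a grid tiling.

**The multiplicities.** This tiling uses:

- five non-plain blocks for each row, determined by its label;
- one L-key or R-key for each wired block;
- one A-key and one B-key for each pair s(σ,k)→s(σ,k+1);
- one central key and (p−5)q plain squares.

All these counts are determined by how often each pair u→v occurs as a pair of consecutive labels.

The pairs with k≤K or k≥m are known explicitly, since Lemma 5(ii) makes the tiles at positions K+1 and m blank. All other pairs have phases 33. For these, fix the side σ and the class of k, and note that k≡x (mod 3) and σ≡y (mod 2). The count of a tile pair other than (blank, blank) is the corresponding entry of z, minus the contribution of the explicitly known pairs. The count of (blank, blank) then follows from the total number of positions.

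These formulas depend only on K, and they can be evaluated in time polynomial in log K. We use them to define $I_K$, whether or not K∈S. ∎

## 7. Proofs of the main results

All the decision problems are in NEXP. Rounding every coordinate down preserves a packing of integer rectangles, so one can guess and check integer positions for the at most exponentially many items.

For hardness, we reduce from deciding whether K∈D lies in S. We use the parameters (5). The finitely many small values of K are handled by a table.

### Proof of Theorem 1(a)

Compute $I_K$. If it has a negative entry, or if $\Delta(I_K)\ne0$, then K∉S by Proposition 10 and Lemma 8. In that case, output one plain square and a 1×M² container, which is a no-instance.

Otherwise, output W, H and $I_K$. If K∈S, Proposition 10 gives a packing without rotations. Conversely, any packing of $I_K$, even with rotations, is a grid tiling by Lemma 8. Proposition 9 then gives K∈S. ∎

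### Proof of Theorem 1(b)

Put Γ=2WH and

$$\Phi(I)=\Gamma^3\Delta_1+\Gamma^2\Delta_2+\Gamma\Delta_3+\Delta_4.$$

If I can be packed, then each $\Delta_i$ is a difference of two integers in [0,WH], so $|\Delta_i|\le\Gamma/2$. By Lemma 8, Φ(I)=0 if the packing is a grid tiling, and Φ(I)≥1 otherwise.

Give each item the positive integer profit

$$\Gamma^3\cdot\text{area}-\Gamma^2\rho\cdot\text{height}-\Gamma f+e,$$

where e=f=0 for keys. With Φ₀=Φ(∅), the total profit of I is Φ₀−Φ(I). So the target Φ₀ can be reached if and only if a grid tiling exists. By Propositions 9 and 10, this happens if and only if K∈S. ∎

### Proof of Theorem 1(c)

If $I_K$ fails the test in part (a), output three plain squares, an M×M bin and N=1. Otherwise, put $N=\Phi_0^{\lceil1/\varepsilon\rceil}$ and output the multiplicities $N\cdot I_K$.

If K∈S, then N bins suffice. If K∉S, then every bin holds profit at most Φ₀−1, while the total profit is NΦ₀. The number of bins is then at least

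$$\frac{N\Phi_0}{\Phi_0-1}>N+\frac N{\Phi_0}\ge N+N^{1-\varepsilon}.\qquad∎$$

### Proof of Theorem 2

Put J=p+q. Multiply the values of all symbols by J, and replace M by JM+1. Define the blocks, keys and container using these new values. The number of types is unchanged.

Properties (V1) and (V2) still hold. Property (V3) was used only in Lemma 8, so Propositions 9 and 10 remain valid. It therefore suffices to show that every tiling by translates is a grid tiling.

Now the sides of blocks are congruent to 1 modulo J, and the sides of keys are congruent to 0. The number of blocks on a generic horizontal line is thus congruent to p modulo J. It is at most W/M<p+1, so it equals p. Likewise, the number of blocks on a generic vertical line is congruent to q and is at most H/(M−F)<2q, so it equals q.

In particular, (★) holds. As in the proof of Lemma 8, the blocks form p columns. Each column has q blocks, and hence has Σf=F and the standard y-ranges.

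Suppose there is a gap between blocks (i,j) and (i+1,j). A generic vertical line through the gap meets exactly q blocks, all from columns i and i+1. Their f's sum to at most 2F, so they cover length at least qM−2F=H−F of the line. But no block covers the part of the line with (j−1)M<y<jM−F, which has length M−F>F. This is a contradiction.

The same argument excludes gaps at the left and right sides of the container. So the blocks form an array in standard position. ∎

### Proof of Corollary 3

The unary problem is in NP, since a list of integer positions is a certificate. Every number produced in the proof of Theorem 1(a) is at most $K^{O(1)}=2^{O(|w|)}$. A polynomial-time algorithm for the unary problem would therefore put ℒ in EXP, giving EXP=NEXP.

As observed in [1] for their tiles, a problem specified by a constant number of unary integers has only polynomially many instances of each length. By Mahaney's theorem [14], such a sparse language is not NP-hard unless P=NP. By padding, P=NP implies EXP=NEXP (see [13]). ∎
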